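\documentclass{amsart}

\usepackage{amssymb,amsthm,enumerate}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\eps}{\epsilon}
\newcommand{\ul}{\underline}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newcommand{\step}[2]{\smallskip\noindent\textbf{\boldmath Step #1. #2}}

\numberwithin{equation}{section}

\begin{document}

\title[Singular Spectrum Beyond the Finite Measure Setting]{Transfer Matrices and Singular Spectrum Beyond the Finite Measure Setting}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the norms of the transfer matrices govern the singular spectrum of a one-dimensional Schr\"odinger operator at Lebesgue almost every energy, for every bounded potential. First, the Oseledets--Ruelle theorem holds down to the scale of power laws: growth like $n^\gamma$ produces a solution decaying like $n^{-\gamma}$. Second, for almost every boundary condition, the spectral measure of a typical interval of length $1/N$ is the reciprocal of the $N$-th partial sum of the Simon--Stolz series, up to logarithms. This computes its local dimensions, and it comes with a converse to the Simon--Stolz criterion. We also prove that, for almost every rank one perturbation and in any dimension $d$, continuous spectrum forces upper transport exponents of at least $1/d$. For ergodic operators over infinite measure spaces we obtain a classification of the spectral type, and an example with a mobility edge on one half-line and fractional-dimensional spectrum on the other.
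\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the discrete Schr\"odinger operator
\begin{equation}\label{eq:H}
(Hu)_n=u_{n-1}+u_{n+1}+V_nu_n
\end{equation}
with a bounded real potential $V$. It acts in $\ell^2(X)$, where $X$ is $\Z$ or $\Z_+=\{0,1,\dots\}$. The motivating case is $V_n=V_\omega(n)=f(T^n\omega)$, where $T$ is an invertible ergodic transformation preserving a $\sigma$-finite measure $\mu$. Write $\vec u_n=(u_n,u_{n-1})^\top$. The transfer matrix $A(E,n,k)$ takes $\vec u_k$ to $\vec u_n$ for each solution of $Hu=Eu$ on $\Z$, and $A(E,n)=A(E,n,0)$.

When $\mu$ is finite, two facts about the Lyapunov exponent $L(E)$ describe Lebesgue almost every energy.
\begin{enumerate}[(i)]
\item The Oseledets--Ruelle theorem \cite{Ru}: if $L(E)>0$, some solution decays at the rate at which $\|A(E,n)\|$ grows.
\item Kotani theory \cite{K84,K86,SW}: the absolutely continuous spectrum lives on $\{L=0\}$, and for almost every value of $V_0$ the spectral measure is pure point on $\{L>0\}$.
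\end{enumerate}
Boshernitzan, Damanik, Fillman and Luki\'c \cite{BDFL} began the study of infinite $\mu$. They found that $L(E)$ need not exist, and they asked what becomes of Kotani theory. In their setting the transfer matrices can grow at intermediate and irregular rates. The absolutely continuous part can still be read off from the norms $\|A(E,n)\|$, by a theorem of Last and Simon \cite{LS} that holds for all potentials. Our purpose is to supply the corresponding theory for the singular part.

It turns out that no dynamical hypothesis is needed. Let $\nu_\lambda$ be the spectral measure of $\delta_0$ for $H_\lambda=H+\lambda\langle\delta_0,\cdot\rangle\delta_0$. On $\Z_+$, the parameter $\lambda$ is a boundary condition. Put
\[
S_N(E)=\sum_{n\in X,\ |n|\le N}\|A(E,n)\|^{-2}.
\]
We prove the following for \emph{every} bounded potential.
\begin{enumerate}
\item[(i')] At almost every energy where $\|A(E,n)\|$ is polynomially bounded, there is a solution with
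\[
\|\vec\psi_n\|=\|A(E,n)\|^{-1}\,n^{o(1)},\qquad n\to\infty.
\]
Theorem~\ref{t:ruelle} covers all rates of growth.
\item[(ii')] For almost every $\lambda$, $\nu_\lambda$-almost every $E$, and all large $N$,
\[
\frac{(\log N)^{-7}}{S_N(E)}\le\nu_\lambda\Big(E-\frac1N,E+\frac1N\Big)\le\frac{(\log N)^{3}}{S_N(E)}.
\]
Moreover, $E$ is an eigenvalue if $\sum_n\log^3(2+|n|)\,\|A(E,n)\|^{-2}<\infty$. This is Theorem~\ref{t:measure}.
\end{enumerate}
In particular, if $\|A(E,n)\|=|n|^{\gamma+o(1)}$, then for almost every $\lambda$ the spectral measure is pure point where $\gamma>1/2$ and has exact dimension $1-2\gamma$ where $\gamma\le1/2$.

These conclusions were known for special models. Kiselev, Last and Simon \cite{KLS} obtained the dimension $1-2\gamma$ for random decaying potentials, and Zlato\v s \cite{Z} computed the dimension for randomized sparse ones. Both use the subordinacy theory of Jitomirskaya and Last \cite{JL}, which needs the size of the small solution as an input. For general potentials, Simon and Stolz \cite{SS} showed that $S_\infty(E)=\infty$ excludes an eigenvalue. In the other direction, the general result we know of is \cite[Theorem~1.7]{LS}. It turns growth $n^\gamma$ into a solution of size at most $n^{1-\gamma}$, so it requires $\gamma>3/2$ to produce an $\ell^2$ solution. Some energies must be excluded, since $S_\infty(E)<\infty$ is possible without any bounded solution \cite[Section~8]{LS}.

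Throughout, ``almost every'' refers to Lebesgue measure when applied to $E$ or $\lambda$. A \emph{Herglotz function} is a holomorphic self-map of the upper half-plane $\C_+$. Its boundary values are finite and non-zero almost everywhere, and we denote them by the same symbol. We write $\sigma_z$ for the harmonic measure of $z\in\C_+$. Dyadic intervals are half-open, and if $I$ has center $c$, then $z_I=c+i|I|$. Terms $o(1)$ may depend on $E$.

Section~\ref{sec:res} collects estimates on resolvents. We prove (i') in Section~\ref{sec:ruelle} and (ii') in Section~\ref{sec:measure}. Section~\ref{sec:dyn} treats quantum dynamics in any dimension. In Section~\ref{sec:inf} we return to infinite measure spaces. There, a very weak recurrence condition removes the logarithm from the eigenvalue criterion, so that all three spectral types are determined by the norms $\|A(E,n)\|$. Section~\ref{sec:ex} contains an example.

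\section{Boundary Values of Resolvents}\label{sec:res}

We use Kolmogorov's inequality: for a Herglotz function $G$ and $0<\theta<1$,
\begin{equation}\label{eq:kolm}
\int|G|^\theta\,d\sigma_z\le\frac{|G(z)|^\theta}{\cos(\pi\theta/2)}.
\end{equation}
It will be combined with the following consequence of the Borel--Cantelli lemma. If $Y_k\ge0$ and $\sup_k\int_UY_k^\theta\,dE<\infty$ for all $0<\theta<1$ and all bounded intervals $U$, then
\begin{equation}\label{eq:BC}
Y_k(E)\le k^{1+o(1)}\quad\text{for almost every }E.
\end{equation}
This combination is familiar in localization theory; compare \cite{KMP}.

\begin{lemma}\label{l:kolm}
Let $B$ be a bounded operator on $\ell^2$ of a countable set with $\im B\le0$, and let $R(z)=(B-z)^{-1}$. Let $P$ be the projection onto finitely many coordinates, $v$ a unit vector, and $0<\theta<1$. Then
\begin{equation}\label{eq:local}
\int\|P(R(E)-R(z))v\|^\theta\,d\sigma_z(E)\le C_\theta\big(\tr(P\im R(z))\,\langle v,\im R(z)v\rangle\big)^{\theta/2}.
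\end{equation}
In particular, for a bounded interval $U$,
\begin{equation}\label{eq:global}
\int_U\|PR(E)v\|^\theta\,dE\le C_{\theta,U}(\rank P)^{\theta/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $q(w)=\langle w,\im R(z)w\rangle$. Applying \eqref{eq:kolm} to $\langle w,R(\cdot)w\rangle-\re\langle w,R(z)w\rangle$ gives
\[
\int|\langle w,(R(E)-R(z))w\rangle|^\theta\,d\sigma_z\le C_\theta\, q(w)^\theta.
\]
Polarize with $w=t\xi+i^jt^{-1}v$, $0\le j\le3$, and optimize over $t>0$. The result is
\[
\int|\langle\xi,(R(E)-R(z))v\rangle|^\theta\,d\sigma_z\le C_\theta\,(q(\xi)q(v))^{\theta/2}.
\]
Let $\xi$ have independent random signs on the coordinates selected by $P$, and zeros elsewhere. The mean of $q(\xi)$ is $\tr(P\im R(z))$, so the inequalities of Khinchin and Jensen give \eqref{eq:local}. For \eqref{eq:global}, take $z=i$ and use $\|R(i)\|\le1$.
\end{proof}

For $z\in\C_+$, let $\psi^\pm(z)$ be the solution of $Hu=zu$ on $\Z$ that is square-summable at $\pm\infty$ and has $\psi^\pm_0=1$. The functions $-\psi^\pm_{\pm1}$ are Herglotz. Their boundary values therefore define solutions $\psi^\pm(E)$ for almost every $E$. Since $\|A^{-1}\|=\|A\|$ for unimodular $A$,
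\begin{equation}\label{eq:trivial}
\|A(E,n)\|\,\|\vec\psi^\pm_n(E)\|\ge1.
\end{equation}
Let $J_k=[2^k,2^{k+1})\cap\Z$.

\begin{lemma}\label{l:blocks}
{\rm (a)} Given integers $n_k\ge1$, for almost every $E$ we have
\[
\|A(E,n_k)\|\,\|\vec\psi^+_{n_k}(E)\|\le k^{1+o(1)}.
\]
{\rm (b)} For almost every $E$ and either sign,
\[
\sum_{n\in J_k}|\psi^\pm_{\pm n}(E)|^2\le k^{2+o(1)}\sum_{m\in J_{k-1}}\|A(E,\pm m)\|^{-2}.
\]
\end{lemma}

\begin{proof}
Take $B=H-i\langle\delta_0,\cdot\rangle\delta_0$ on $\ell^2(\Z_+)$, and let $\phi$ be the solution with $\vec\phi_0=(1,-i)^\top$. For $0\le m\le n$ we have $\langle\delta_n,R\delta_m\rangle=G\phi_m\psi^+_n$, where $G=\langle\delta_0,R\delta_0\rangle$ is Herglotz. For real $E$, the number $\|\vec\phi_m\|$ is the Hilbert--Schmidt norm of $A(E,m)$. Hence \eqref{eq:global} with $v=\delta_m$ and $v=\delta_{m-1}$ gives
\begin{equation}\label{eq:block}
\int_U\Big(|G(E)|^2\,\|A(E,m)\|^2\,\frac1{\#J}\sum_{n\in J}|\psi^+_n(E)|^2\Big)^{\theta/2}dE\le C_{\theta,U}
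\end{equation}
for $m\ge1$ and finite $J\subset[m,\infty)$.

For (a), take $m=n_k$ and $J=\{m,m+1\}$, and use \eqref{eq:BC} and the boundedness of the one-step matrices. For (b), take $J=J_k$ and average \eqref{eq:block} over $m\in J_{k-1}$. By convexity of $x^{-\theta/2}$, the average of $\|A(E,m)\|^\theta$ is at least the average of $\|A(E,m)\|^{-2}$ raised to the power $-\theta/2$. Now \eqref{eq:BC} gives (b) for the upper sign. The lower sign follows by reflection.
\end{proof}

\section{The Oseledets--Ruelle Theorem at Almost Every Energy}\label{sec:ruelle}

Define the order of growth of the transfer matrices by
\[
\rho(E)=\limsup_{n\to+\infty}\frac{\log(1+\log\|A(E,n)\|)}{\log n}\in[0,1].
\]
It vanishes when the growth is polynomial. This section is devoted to the following theorem.

\begin{theorem}\label{t:ruelle}
For every bounded potential and almost every $E$,
\[
1\le\|A(E,n)\|\,\|\vec\psi^+_n(E)\|\le n^{\rho(E)+o(1)},\qquad n\to+\infty.
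\]
In particular, for almost every $E$ such that $\log\|A(E,n)\|/\log n$ has a limit $\gamma\in[0,\infty]$, we have $\log\|\vec\psi^+_n(E)\|/\log n\to-\gamma$.
\end{theorem}

A union bound over all sites, as in Lemma~\ref{l:blocks}(a), gives only $n^{1+o(1)}$. We will show that, at each scale of the energy, about $\log\|A(E,N)\|$ sites control all sites $n\le N$ whose Weyl function varies appreciably at that scale.

These sites are counted with the entropy of Bessonov and Denisov \cite{BD}, which we restrict to a set of energies. The use of hyperbolic contraction follows Breimesser--Pearson \cite{BP} and Remling \cite{Re}, and the selection of sites scale by scale is in the spirit of Carleson \cite{C}.

\subsection{Hyperbolic geometry}

Let $d$ be the distance of the metric $|dw|/\im w$ on $\C_+$. For $o,p,q\in\C_+$, put
\begin{gather*}
\kappa_o(w)=\frac{w-o}{w-\bar o},\qquad h(p,q)=\log\cosh\frac{d(p,q)}2,\\
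\Theta(p,o,q)=h(p,o)+h(o,q)-h(p,q).
\end{gather*}
The distance formula in the disk gives $|\kappa_o(q)|=\tanh(d(o,q)/2)$ and
\begin{equation}\label{eq:cos}
h(o,q)=-\tfrac12\log(1-|\kappa_o(q)|^2),\qquad\Theta(p,o,q)=-\log\big|1-\ol{\kappa_o(p)}\,\kappa_o(q)\big|.
\end{equation}
The function $h$ is $\frac12$-Lipschitz in each variable. Hence $\Theta$ is $1$-Lipschitz in $o$, and $\Theta(p,o,q)\le d(o,q)$.

For $\im z\ge0$ and $a\le b$, let
\[
\Phi^z_n(w)=\frac1{V_n-z-w},\qquad\Phi^z_{a,b}=\Phi^z_a\circ\dots\circ\Phi^z_{b-1}.
\]
These maps send $\C_+$ into itself, and $\Phi^z_{a,b}$ takes $-u_b/u_{b-1}$ to $-u_a/u_{a-1}$ for every solution $u$. For real $E$ they are isometries, and
\begin{equation}\label{eq:norm}
d(i,\Phi^E_{a,b}(i))=2\log\|A(E,b,a)\|.
\end{equation}
Fix $N$. For $0\le n\le N$, put
\[
m_n(z)=\Phi^z_{n,N}(i),\qquad l_n(E)=(\Phi^E_{0,n})^{-1}(i).
\]
Each $m_n$ is Herglotz. By \eqref{eq:norm} and $\frac d2-\log2\le h\le\frac d2$,
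\begin{equation}\label{eq:defect}
\frac{\|A(E,N,n)\|\,\|A(E,n)\|}{\|A(E,N)\|}\le4\exp\Theta(l_n(E),i,m_n(E)).
\end{equation}

\begin{lemma}\label{l:theta}
Let $0\le a\le b\le N$ and $w,z\in\C_+$, and put
\[
\vartheta(E)=\Theta\big((\Phi^E_{a,b})^{-1}(w),\,m_b(z),\,m_b(E)\big).
\]
Then, for $0<\theta<1$ and every Borel set $Z\subset\R$,
\[
\int e^{\theta\vartheta}\,d\sigma_z\le C_\theta,\qquad\int_Z\vartheta\,d\sigma_z\le\sigma_z(\R\setminus Z)\log2.
\]
\end{lemma}

\begin{proof}
Let $o=m_b(z)$. For $\im\zeta\ge0$, the point $\tilde p(\zeta)=(\Phi^\zeta_{a,b})^{-1}(\bar w)$ lies in the lower half-plane. Thus
\[
s(\zeta)=\frac{\tilde p(\zeta)-\bar o}{\tilde p(\zeta)-o}\,\kappa_o(m_b(\zeta))
\]
is holomorphic, with $|s|<1$ and $s(z)=0$. By \eqref{eq:cos}, $\vartheta=\log|G|$ on $\R$, where $G=i/(1-s)$ is Herglotz and $|G(z)|=1$. The first bound is now \eqref{eq:kolm}. Herglotz functions are outer, so $\int\vartheta\,d\sigma_z=0$. Since $\vartheta\ge-\log2$, the second bound follows.
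\end{proof}

\subsection{Counting active sites}

If $I'$ is one of the two halves of a dyadic interval $I$, then $d(z_I,z_{I'})<1$. Given $\eta\in(0,1)$, call a site $n\in[0,N]$ \emph{active for $I$} if $d(m_n(z_I),m_n(z_{I'}))>\eta$ for at least one half $I'$.

\begin{prop}\label{p:active}
There are $\delta,\Lambda>0$, depending only on $\eta$, with the following property. Let $I$ be a dyadic interval and $Z$ a Borel set such that
\[
\sigma_{z_I}(\R\setminus Z)\le\delta,\qquad h(m_0(z_I),m_0(E))\le K\quad\text{for }E\in Z.
\]
Let $t>0$ and $0<\theta<1$. Then, for all $E\in I$ outside a set of measure at most $C_\theta(3+K/\delta)e^{-\theta t}|I|$, every site $n$ that is active for $I$ satisfies
\[
\Theta(l_n(E),m_n(z_I),m_n(E))\le t+2\Lambda.
\]
\end{prop}

\begin{proof}
Define $\Lambda$ and $\delta$ by $e^{-\Lambda/12}=\eta/4$ and $6e\delta=\tanh^2(\eta/4)$. Write $z=z_I$ and $o_n=m_n(z)$. We introduce an entropy and a length,
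\[
K_n=\int_Zh(o_n,m_n(E))\,d\sigma_z(E)\ge0,\qquad\ell(a,b)=\sum_{j=a+1}^b\log\Big(1+\frac{|I|}{\im o_j}\Big).
\]

\step1{The entropy is almost decreasing.}
For $a\le b$, let $g(\zeta)=\kappa_{o_a}(\Phi^\zeta_{a,b}(o_b))$. This function is holomorphic with $|g|<1$. We claim that
\begin{equation}\label{eq:entropy}
K_a-K_b\ge\frac12\int|g|^2\,d\sigma_z-2\delta.
\end{equation}
Put $p=(\Phi^E_{a,b})^{-1}(o_a)$. Since $\Phi^E_{a,b}$ is an isometry,
\[
h(o_a,m_a(E))=h(p,m_b(E))=h(o_b,m_b(E))+h(p,o_b)-\Theta(p,o_b,m_b(E)).
\]
Also $h(p,o_b)=-\frac12\log(1-|g(E)|^2)\ge\frac12|g(E)|^2$. Integrating over $Z$ and applying Lemma~\ref{l:theta} proves \eqref{eq:entropy}, as $\frac12+\log2<2$.

\step2{If $a$ is active and $\ell(a,b)\ge\Lambda$, then $K_a-K_b\ge\delta$.}
Choose $z'=z_{I'}$ with $d(o_a,m_a(z'))>\eta$. The map $\Phi_j^{z'}$ is a translation by $i|I|/2$ followed by an isometry. The formula $\sinh\frac{d(p,q)}2=\frac{|p-q|}{2\sqrt{\im p\,\im q}}$ therefore gives
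\[
\sinh\frac{d(\Phi^{z'}_j(p),\Phi^{z'}_j(q))}2\le\Big(1+\frac{|I|}{2\im p}\Big)^{-1/2}\sinh\frac{d(p,q)}2.
\]
We iterate this with $p=m_{j+1}(z')$. By the Schwarz--Pick lemma $d(m_j(z'),o_j)\le1$, and so $\im m_j(z')\le3\im o_j$. Using $1+x/6\ge(1+x)^{1/6}$, we obtain
\[
d\big(m_a(z'),\Phi^{z'}_{a,b}(o_b)\big)\le2\sinh(\tfrac12)\,e^{-\ell(a,b)/12}\le\eta/2.
\]
Thus $|g(z')|\ge\tanh(\eta/4)$. Harnack's inequality gives $\sigma_{z'}\le e\,\sigma_z$, and $|g|^2$ is subharmonic. Hence $\int|g|^2d\sigma_z\ge e^{-1}|g(z')|^2\ge6\delta$, and the claim follows from \eqref{eq:entropy}.

\step3{For $E\in I$ and $a\le n$, we have $d(o_a,\Phi^E_{a,n}(o_n))\le2\ell(a,n)$.}
By the triangle inequality, this distance is at most
\[
\sum_{j=a+1}^nd\big(\Phi^z_{j-1}(o_j),\Phi^E_{j-1}(o_j)\big)=\sum_{j=a+1}^nd(o_j+z,o_j+E).
\]
Go from $o_j+E$ to $o_j+z$ first vertically and then horizontally. With $x=|I|/\im o_j$, this path has length at most $\log(1+x)+\frac x{1+x}\le2\log(1+x)$.

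\step4{Conclusion.}
We may assume that some site is active. Let $a_1$ be the first one, and let $a_{j+1}$ be the first active site after $a_j$ with $\ell(a_j,a_{j+1})\ge\Lambda$. This produces sites $a_1,\dots,a_r$. By Steps 1 and 2,
\[
(r-1)\delta\le K_{a_1}\le K_0+2\delta\le K+2\delta,
\]
so $r\le3+K/\delta$. On $I$ we have $dE\le C|I|\,d\sigma_z$. By Lemma~\ref{l:theta} and Chebyshev's inequality, outside a subset of $I$ of the stated measure,
\[
\Theta(l_{a_j}(E),o_{a_j},m_{a_j}(E))\le t,\qquad1\le j\le r.
\]
For any active $n$ there is $a=a_j\le n$ with $\ell(a,n)<\Lambda$. Applying the isometry $\Phi^E_{a,n}$ and then Step 3, we get
\[
\Theta(l_n(E),o_n,m_n(E))=\Theta\big(l_a(E),\Phi^E_{a,n}(o_n),m_a(E)\big)\le t+2\Lambda.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{t:ruelle}}

The lower bound is \eqref{eq:trivial}. Fix $M\in\N$ and a rational $\alpha>0$, and let
\[
Z=\{E\in[-M,M):\log\|A(E,n)\|\le Mn^\alpha\text{ for all }n\ge1\}.
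\]
Every $E$ with $\rho(E)<\alpha$ lies in such a set. It is therefore enough to prove the upper bound $n^{\alpha+o(1)}$ almost everywhere on $Z$.

Fix $\eta\in(0,1/40)$. Call a dyadic interval $I\subset[-M,M)$ \emph{good} if $|I|\le1$ and $\sigma_{z_I}(\R\setminus Z)\le\delta$. This notion does not involve $N$. By Fatou's theorem, almost every $E\in Z$ lies in a dyadic interval $I_0(E)$ such that all dyadic $I$ with $E\in I\subset I_0(E)$ are good.

If $I\subset[-M,M)$ has length one, then $|m_n(z_I)|\le1$ for all $n$. Since $V$ is bounded, the relation $m_n=\Phi_n(m_{n+1})$ confines $m_n(z_I)$ to a compact subset of $\C_+$ independent of $n$ and $N$. For shorter dyadic intervals the Schwarz--Pick lemma then gives
\begin{equation}\label{eq:apriori}
d(m_n(z_I),i)\le C+\log_2(1/|I|).
\end{equation}

Let $N=2^k$. We discard two sets of energies. First, consider all good $I$ with $|I|\ge N^{-18}$. By \eqref{eq:norm} and \eqref{eq:apriori}, Proposition~\ref{p:active} applies to them with $K=CN^\alpha$. Take $t=(\alpha+\eta)\log N$, and choose $\theta<1$ with $\theta(\alpha+\eta)>\alpha$. The exceptional sets have total measure at most $CkN^{\alpha-\theta(\alpha+\eta)}$.

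Second, for $n<N$ let $R_n$ be the resolvent of the restriction of $H-i\langle\delta_{N-1},\cdot\rangle\delta_{N-1}$ to $[n,N-1]$, so that $m_n=\langle\delta_n,R_n\delta_n\rangle$. Applying \eqref{eq:global} to each matrix entry gives $\int_{-M}^M\sum_n\|R_n(E)\|^{1/2}dE\le CN^3$. Thus $\max_n\|R_n(E)\|\le N^8$ outside a set of measure $C/N$. For such $E$, the resolvent identity yields
\begin{equation}\label{eq:fine}
|m_n(z_I)-m_n(E)|\le4N^{-2}\qquad\text{if }E\in I,\ |I|=N^{-18},\ 0\le n\le N.
\end{equation}

Both measures are summable in $k$. Hence almost every $E\in Z$ is discarded for only finitely many $k$. Fix such an $E$, a large $k$, and $0\le n\le N$. Descend through the dyadic intervals containing $E$, starting from $I_0(E)$. Stop at the first interval $I$ for which $n$ is active or $|I|=N^{-18}$. Each earlier step moves the value of $m_n$ by at most $\eta$, so
\[
d(m_n(z_I),i)\le C(E)+18\eta k.
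\]
If $n$ is active for $I$, then $\Theta(l_n(E),m_n(z_I),m_n(E))\le t+2\Lambda$. Otherwise $|I|=N^{-18}$. In that case $\im m_n(z_I)\ge1/N$ because $18\eta<\log2$, and \eqref{eq:fine} gives
\[
\Theta(l_n(E),m_n(z_I),m_n(E))\le d(m_n(z_I),m_n(E))\le1.
\]
In both cases, moving the middle point to $i$ gives
\[
\Theta(l_n(E),i,m_n(E))\le(\alpha+30\eta)\log N+C(E,\eta).
\]
Let $\eta\to0$ along a sequence. By \eqref{eq:defect}, for almost every $E\in Z$ and $N=2^k$,
\[
\max_{0\le n\le N}\|A(E,N,n)\|\,\|A(E,n)\|\le N^{\alpha+o(1)}\|A(E,N)\|.
\]
Finally, $\|\vec\psi^+_n\|\le\|A(E,N,n)\|\,\|\vec\psi^+_N\|$, and Lemma~\ref{l:blocks}(a) gives $\|A(E,N)\|\,\|\vec\psi^+_N\|\le k^{1+o(1)}$. Choosing $k$ with $N/2<n\le N$ finishes the proof. \qed

\section{The Spectral Measures}\label{sec:measure}

\begin{theorem}\label{t:measure}
Let $V$ be bounded and let $X$ be $\Z$ or $\Z_+$. For almost every $\lambda$, the following hold for $\nu_\lambda$-almost every $E$.
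\begin{enumerate}[{\rm (a)}]
\item For all sufficiently large $N$,
\[
(\log N)^{-7}\le S_N(E)\,\nu_\lambda\big(E-\tfrac1N,E+\tfrac1N\big)\le(\log N)^3.
\]
\item If $\sum_{n\in X}\log^{a}(2+|n|)\,\|A(E,n)\|^{-2}<\infty$ for some $a>2$, then $E$ is an atom of $\nu_\lambda$. If $S_\infty(E)=\infty$, it is not.
\end{enumerate}
\end{theorem}

The last assertion is the criterion of Simon and Stolz, included for comparison.

We recall three facts about rank one perturbations of a bounded self-adjoint operator $H$; see \cite{S,SW}. Let $R_\lambda(z)=(H_\lambda-z)^{-1}$ and $F_\lambda=\langle\delta_0,R_\lambda\delta_0\rangle$, and drop the subscript when $\lambda=0$.
\begin{enumerate}
\item[(R1)] We have $1/F_\lambda=1/F+\lambda$, and $\psi(z)=R_\lambda(z)\delta_0/F_\lambda(z)$ does not depend on $\lambda$. Neither does
\[
Q(z)=\|\psi(z)\|^2=\frac{\im F_\lambda(z)}{|F_\lambda(z)|^2\,\im z}.
\]
\item[(R2)] Spectral averaging: $\int\nu_\lambda\,d\lambda$ is Lebesgue measure. So a given Lebesgue null set is $\nu_\lambda$-null for almost every $\lambda$.
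\item[(R3)] The Aronszajn--Donoghue theorem: $Q(E+i\eps)$ increases as $\eps\downarrow0$. The set where it stays bounded contains all atoms of $\nu_\lambda$ and is null for the continuous part of $\nu_\lambda$.
\end{enumerate}
For the operator \eqref{eq:H}, $\psi_n=\psi_n^+$ when $n\ge0$ and $\psi_n=\psi_n^-$ when $n\le0$.

\begin{proof}[Proof of Theorem~\ref{t:measure}]
Let $P_N$ project onto $\{n\in X:|n|\le N\}$. Put $M_N=\|P_N\psi(E)\|^2$ and $Q_N=Q(E+i/N)$. We compare $S_N$, $M_N$, $Q_N$ and the measure in turn, for $N=2^k$. Steps 1--3 hold for almost every $E$. In particular, we may assume that $F(E+i/N)$ tends to a finite non-zero limit.

\step1{$S_N\le2M_{2N}$ and $M_N\le k^{2+o(1)}S_N$.}
The first inequality follows from \eqref{eq:trivial}. For the second, sum Lemma~\ref{l:blocks}(b) over the dyadic blocks.

\step2{$Q_N\le17M_N$ for large $k$.}
The sequence $u=F(E)\psi(E)$ satisfies $(H-E)u=\delta_0$. Let $\chi_n=\max(0,1-|n|/N)$ and $z=E+i/N$. Then
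\[
R(z)\delta_0=\chi u-R(z)\big([H,\chi]u-iN^{-1}\chi u\big).
\]
Since $\|R(z)\|\le N$ and $\|[H,\chi]u\|\le2N^{-1}\|P_Nu\|$, we get $\|R(z)\delta_0\|\le4\|P_Nu\|$. Divide by $|F(z)|$.

\step3{$M_N\le k^{2+o(1)}Q_N$.}
Let $I$ be dyadic of length $1/N$. We have $\langle\delta_0,\im R(z_I)\delta_0\rangle=|I|\,\|R(z_I)\delta_0\|^2$, and $\|R(z_I)\delta_0\|\le2\|R(E+i/N)\delta_0\|$ for $E\in I$. So \eqref{eq:local} and the inequality $x^{\theta/2}\le1+x$ give
\[
\int_I\Big(\frac{\|P_NR(E)\delta_0\|}{\|R(E+i/N)\delta_0\|}\Big)^\theta dE\le C|I|\big(1+|I|\tr(P_N\im R(z_I))\big).
\]
By Harnack's inequality,
\[
\sum_I|I|\tr(P_N\im R(z_I))\le C\int_\R\tr(P_N\im R(E+i/N))\,dE=C\pi\rank P_N\le C'N.
\]
Summing over $I$, we see that the integral over any bounded interval is bounded uniformly in $k$. Now apply \eqref{eq:BC}.

\step4{Comparison with the measure.}
Fix any $\lambda$, and write $\eps=1/N$ and $v_N=\nu_\lambda(E-\eps,E+\eps)$. We claim that for $\nu_\lambda$-almost every $E$,
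\begin{equation}\label{eq:vQ}
\tfrac12v_N\le1/Q_N\le k^{4+o(1)}v_N.
\end{equation}
Let $I_j=[j\eps,(j+1)\eps)$ and $E\in I_{j(E)}$. Then
\[
\eps|F_\lambda(E+i\eps)|\le C\sum_j\frac{\nu_\lambda(I_j)}{1+|j-j(E)|}.
\]
Only $O(N)$ of these intervals meet the support of $\nu_\lambda$, so
\[
\int\frac{\eps|F_\lambda(E+i\eps)|}{\nu_\lambda(I_{j(E)})}\,d\nu_\lambda(E)\le Ck.
\]
By the Borel--Cantelli lemma, $\eps|F_\lambda(E+i\eps)|\le k^{2+o(1)}v_N$ for $\nu_\lambda$-almost every $E$. On the other hand, $\eps\im F_\lambda(E+i\eps)\ge v_N/2$ always. Since $1/Q_N=(\eps|F_\lambda|)^2/(\eps\im F_\lambda)$, both halves of \eqref{eq:vQ} follow.

\smallskip
By (R2), for almost every $\lambda$ all four steps apply at $\nu_\lambda$-almost every $E$. The function $Q(z)\im z=\im(-1/F(z))$ is positive and harmonic, so $Q_{2N}\le CQ_N$. For $2^k\le N<2^{k+1}$, monotonicity now gives
\[
k^{-6-o(1)}\le S_{2^k}\,v_{2^{k+1}}\le S_N\,v_N\le S_{2^{k+1}}\,v_{2^k}\le k^{2+o(1)},
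\]
which proves (a).

If the series in (b) converges, then $\psi(E)\in\ell^2(X)$ by Lemma~\ref{l:blocks}(b). So $Q_N$ is bounded by Step 2, and (R3) applies. Conversely, $Q_N$ is bounded at an atom. Then $\psi(E)\in\ell^2(X)$ by Fatou's lemma, and $S_\infty(E)<\infty$ by Step 1.
\end{proof}

The lower and upper local dimensions of a measure $\nu$ at $E$ are the lower and upper limits of $\log\nu(E-\eps,E+\eps)/\log\eps$ as $\eps\downarrow0$. They determine its Hausdorff and packing dimensions.

\begin{coro}\label{c:dim}
For almost every $\lambda$ and $\nu_\lambda$-almost every $E$, the local dimensions of $\nu_\lambda$ at $E$ are
\begin{equation}\label{eq:dims}
\ul D(E)=\liminf_{N\to\infty}\frac{\log S_N(E)}{\log N},\qquad\ol D(E)=\limsup_{N\to\infty}\frac{\log S_N(E)}{\log N}.
\end{equation}
If $\|A(E,n)\|=|n|^{\gamma+o(1)}$ as $|n|\to\infty$ in $X$, both equal $\max(0,1-2\gamma)$. If also $\gamma>1/2$, then $E$ is an eigenvalue, with an eigenvector satisfying $\|\vec u_n\|=|n|^{-\gamma+o(1)}$.
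\end{coro}

\begin{proof}
Only the last statement needs comment. At an atom, $\lim_{\eps\downarrow0}\eps R_\lambda(E+i\eps)\delta_0$ is an eigenvector proportional to $\psi(E)$. Apply Theorem~\ref{t:ruelle}, its reflection, and (R2).
\end{proof}

\section{Quantum Dynamics}\label{sec:dyn}

In this section $H$ is any bounded self-adjoint operator on $\ell^2(X)$, where $0\in X\subset\Z^d$. For $p>0$, consider the moments
\[
\mathcal M^p_\lambda(\tau)=\frac2\tau\int_0^\infty e^{-2t/\tau}\sum_{n\in X}|n|^p\,|\langle\delta_n,e^{-itH_\lambda}\delta_0\rangle|^2\,dt.
\]
The Guarneri--Combes--Last bound \cite{G,La} gives growth of order at least $\tau^{\alpha p/d}$ if $\nu_\lambda$ has an $\alpha$-continuous component. For almost every $\lambda$, we show that any continuous component, even a zero-dimensional one, gives the exponent corresponding to $\alpha=1$ along a sequence of times.

\begin{theorem}\label{t:dyn}
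For almost every $\lambda$, if $\nu_\lambda$ is not pure point, then for every $p>0$,
\[
\limsup_{\tau\to\infty}\,\tau^{-p/d}(\log\tau)^{3+3p/d}\mathcal M^p_\lambda(\tau)=\infty.
\]
\end{theorem}

For random operators with independence and a Wegner estimate, Germinet and Klein \cite{GK} obtained the transport exponent $1/(2d)$ in the limit $p\to\infty$, assuming only that strong dynamical localization fails.

\begin{proof}
Let $\eps_k=2^{-k}$, and let $\Pi_k$ project onto $\{|n|^d\le2^k/k^3\}$. Put $e_k(x)=\eps_k\|\Pi_kR(x+i\eps_k)\|_{\rm HS}$. By the spectral theorem,
\[
\int_\R e_k(x)^2\,dx=\pi\eps_k\rank\Pi_k\le Ck^{-3}.
\]
Hence, for almost every $x$, we have $\sum_ke_k(x)<\infty$ and $F$ has a finite non-zero boundary value at $x$. Fix $\lambda$ such that this holds $\nu_\lambda$-almost everywhere. By (R2), almost every $\lambda$ qualifies.

Suppose that the upper limit in the theorem is finite for some $p$. Write $u(z)=R(z)\delta_0$ and $q_k(z)=\|(1-\Pi_k)u(z)\|/\|u(z)\|$. By Plancherel's theorem and (R1), the averaged probability of being outside the range of $\Pi_k$ at time $\tau=2^k$ is
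\[
\frac1\pi\int q_k(E+i\eps_k)^2\,\im F_\lambda(E+i\eps_k)\,dE=\iint q_k(E+i\eps_k)^2\,d\sigma_{x+i\eps_k}(E)\,d\nu_\lambda(x).
\]
By Chebyshev's inequality, this is $O(k^{-3})$. Let $\zeta_k=\zeta_k(x)$ minimize $q_k$ on the segment $[x-\eps_k,x+\eps_k]+i\eps_k$. Then $\int q_k(\zeta_k)^2d\nu_\lambda=O(k^{-3})$, so $\sum_kq_k(\zeta_k)<\infty$ for $\nu_\lambda$-almost every $x$.

We have $|\zeta_k-\zeta_{k-1}|\le4\eps_k$. The resolvent identity gives $\eps_k\|\Pi_kR(\zeta_k)\|\le2e_k(x)$ and $u(\zeta_k)=u(\zeta_{k-1})+(\zeta_k-\zeta_{k-1})R(\zeta_k)u(\zeta_{k-1})$. Therefore
\[
(1-q_k(\zeta_k))\,\|u(\zeta_k)\|\le\|\Pi_ku(\zeta_k)\|\le(1+8e_k(x))\,\|u(\zeta_{k-1})\|.
\]
Since both series converge, $\|u(\zeta_k)\|$ is bounded. So is $\|u(x+i\eps_k)\|\le2\|u(\zeta_k)\|$, and hence $Q(x+i\eps_k)$. By (R3), $\nu_\lambda$ is pure point.
\end{proof}

\section{Consequences in the Infinite Measure Setting}\label{sec:inf}

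Let $T$ be a conservative, ergodic, invertible, measure-preserving transformation of a $\sigma$-finite space $(\Omega,\mu)$; see \cite{A} for background. Let $f:\Omega\to\R$ be bounded and measurable, and $V_\omega(n)=f(T^n\omega)$. Again $X$ is $\Z$ or $\Z_+$.

Replacing $\omega$ by $T\omega$ changes $\|A(E,n)\|$ by a factor that is bounded above and below uniformly in $n$. For each $E$, the exponents \eqref{eq:dims} are therefore almost surely constant, and from now on $\ul D(E)$ and $\ol D(E)$ denote these constants. For the same reason, each of the following conditions holds either almost surely or almost never:
\begin{align*}
\mathcal P&=\{E:S_\infty(E)<\infty\text{ a.s.}\},\\
\mathcal A^\pm&=\Big\{E:\liminf_{N\to\infty}\frac1N\sum_{n=1}^N\|A(E,\pm n)\|^2<\infty\text{ a.s.}\Big\}.
\end{align*}
Put $\mathcal A=\mathcal A^+$ if $X=\Z_+$, and $\mathcal A=\mathcal A^+\cup\mathcal A^-$ if $X=\Z$.

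Our recurrence condition is that, for a set $Y$ with $0<\mu(Y)<\infty$ and both signs,
\begin{equation}\label{eq:loglog}
\lim_{n\to\infty}\frac1{\log\log n}\sum_{j=1}^n\chi_Y(T^{\pm j}\omega)=\infty\qquad\text{for $\mu$-a.e.\ }\omega.
\end{equation}
By Hopf's ratio ergodic theorem, it does not depend on $Y$.

Call the family \emph{diffuse} if $\mu\{\omega:V_\omega\in\mathcal N\}=0$ for every Borel set $\mathcal N\subset\R^\Z$ that meets each line $V+\R\delta_0$ in a Lebesgue null set. This expresses that $V_\omega(0)$ has an absolutely continuous law given the other values, as in \cite{K86,SW}.

\begin{theorem}\label{t:inf}
For almost every $(\omega,\lambda)$, the spectral measure $\nu_{\omega,\lambda}$ has the following properties.
\begin{enumerate}[{\rm (a)}]
\item Its local dimensions are $\ul D(E)$ and $\ol D(E)$ at $\nu_{\omega,\lambda}$-almost every $E$.
\item It is absolutely continuous on $\mathcal A$, singular off $\mathcal A$, and continuous off $\mathcal P$.
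\item If \eqref{eq:loglog} holds, it is pure point on $\mathcal P$. Its absolutely continuous, pure point and singular continuous parts are then its restrictions to $\mathcal A$, $\mathcal P$ and $\R\setminus(\mathcal A\cup\mathcal P)$.
\end{enumerate}
If the family is diffuse, these statements hold with $\lambda=0$ for almost every $\omega$.
\end{theorem}

\begin{proof}
We use Fubini's theorem and (R2) to discard null sets of pairs $(\omega,E)$. Part (a) is then Corollary~\ref{c:dim}.

By \cite[Theorem~1.1]{LS}, the condition defining $\mathcal A^\pm$ describes an essential support of the absolutely continuous spectrum on the corresponding half-line. So $\mathcal A$ agrees, up to a null set, with the set where $1/F(E)$ is not real. By (R1), $\nu_{\omega,\lambda}$ is absolutely continuous on this set and singular off it. Together with Theorem~\ref{t:measure}(b), this proves (b).

For (c), it suffices to show that $\sum_{n\ge2}(\log n)^3\|A(E,n)\|^{-2}<\infty$ for almost every $(\omega,E)\in\Omega\times\mathcal P$; if $X=\Z$, the negative half-line is symmetric. The Wronskian of $\psi^+$ and $\psi^-$ is a Herglotz function up to sign. We may therefore fix $E\in\mathcal P$ such that, for almost every $\omega$, the solutions $\psi^\pm(E)$ exist, are independent, and satisfy Lemma~\ref{l:blocks}(b).

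Write $A_n=A(E,n)$, and let $e_n$ be a real unit vector with $\|A_ne_n\|=\|A_n\|^{-1}$. For $v\in\C^2$ we have $\|A_nv\|\ge\|A_n\|\,|\det(e_n,v)|$. As in \cite{Ru,LS}, it follows that
\[
|\det(e_{n+1},e_n)|\le\|A_{n+1}e_n\|/\|A_{n+1}\|\le C\|A_n\|^{-2}.
\]
Hence the lines $\R e_n$ converge to a line $\R e$, and $\|A_nv\|\ge c(v)\|A_n\|\to\infty$ for $v\notin\C e$. By Lemma~\ref{l:blocks}(b), $\|\vec\psi^+_n\|$ does not tend to infinity. So $\vec\psi^+_0\in\C e$, and thus $\vec\psi^-_0\notin\C e$. Consequently $\|\vec\psi^-_n\|$ is comparable to $\|A_n\|$ for $n\ge0$, and the quantities
\[
t_n=\sum_{j\ge n}\|\vec\psi^-_j\|^{-2},\qquad W(\omega)=t_0\,\|\vec\psi^-_0\|^2
\]
are finite almost surely.

The solution $\psi^-$ for $T\omega$ is a multiple of the shift of the one for $\omega$. Therefore $W(T^n\omega)=t_n\|\vec\psi^-_n\|^2$, that is,
\[
t_{n+1}=t_n\big(1-1/W(T^n\omega)\big).
\]
Choose a set $Y$ of finite positive measure on which $W$ is bounded. Each visit to $Y$ reduces $t_n$ by a fixed factor, so \eqref{eq:loglog} gives $t_n\le(\log n)^{-5}$ for large $n$. Thus $\sum_{n\in J_k}\|A_n\|^{-2}=O(k^{-5})$, and the weighted series converges. Theorem~\ref{t:measure}(b) now gives (c).

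Finally, let $\mathcal G$ be the Borel set of bounded potentials whose spectral measure has the asserted properties. Let $\mathcal G'$ consist of those $V$ with $V+\lambda\delta_0\in\mathcal G$ for almost every $\lambda$. We have shown that $V_\omega\in\mathcal G'$ almost surely. The set $\mathcal G'\setminus\mathcal G$ meets each line $V+\R\delta_0$ in a null set. For a diffuse family, therefore, $V_\omega\in\mathcal G$ almost surely.
\end{proof}

\section{Different Spectral Types in Forward and Backward Time}\label{sec:ex}

For a diffuse family with finite $\mu$, fact (ii) of the introduction leaves no room for singular continuous spectrum, and the two half-lines have the same spectral type. Both statements fail for infinite $\mu$. Like the example in \cite[Section~3]{BDFL}, ours is a tower with asymmetric columns.

Let $H^\pm_\omega$ be the restriction of the whole-line operator $H_\omega$ to $\pm\Z_+$. For $|E|<2$, define $\beta=\beta(E)\in(0,2)$ by $2\cosh\beta=4-E$. Let $E_c=4-2\cosh1\approx0.91$, so that $\beta(E_c)=1$.

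\begin{theorem}\label{t:ex}
There is a diffuse family over an infinite measure space such that, almost surely, the spectra of $H_\omega$ and $H^\pm_\omega$ contain $[-2,2]$ and the following hold.
\begin{enumerate}[{\rm (a)}]
\item $H_\omega$ and $H^-_\omega$ are purely singular continuous on $(-2,2)$, with local dimensions $\ul D(E)=1/(1+\beta(E))$ and $\ol D(E)=1$.
\item $H^+_\omega$ is pure point on $(-2,E_c)$ and purely singular continuous on $(E_c,2)$.
\end{enumerate}
\end{theorem}

\subsection{The construction}

Put $\ell_0=1$ and
\[
r_k=\lceil e^{2\ell_k}\rceil,\qquad w_{k+1}=2^{k+1}(\ell_k+r_k),\qquad\ell_{k+1}=w_{k+1}^3.
\]
The base of the tower consists of pairs $(x,\xi)$. Here $x$ is a $2$-adic integer outside $\Z$, distributed by Haar measure, and $\xi=(\xi_{m,j})_{m\in\Z,\,j\in\N}$ has independent entries uniform in $[0,1]$. The base map adds one to $x$ and shifts the index $m$. It is ergodic, being the product of an ergodic map and a mixing one.

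If $x$ has $2$-adic valuation $k$, the column over $(x,\xi)$ has levels $1\le j\le\ell_k+r_k$, and
\[
f(x,\xi,j)=4\chi_{[1,\ell_k]}(j)+\frac{\xi_{0,j}}{\ell_k+r_k}.
\]
The tower map is conservative and ergodic, its invariant measure is infinite, and the family is diffuse.

Thus $V_\omega$ is a concatenation of blocks. A block of rank $k$ is a \emph{barrier} of length $\ell_k$ followed by a \emph{free stretch} of length $r_k$. The free stretches put $[-2,2]$ in the three spectra.

Fix $|E|<2$. The random terms in a block sum to at most one. By Gronwall's inequality, transfer matrices within a free stretch are uniformly bounded, and those across $j$ sites of a barrier have norm at most $Ce^{\beta j}$. The latter norm is also at least $e^{\beta j}$. Indeed, up to sign, one entry is the determinant of $H_\omega-E$ restricted to these sites. That matrix is bounded below by $2-E>0$, so the random terms can only increase its determinant from $\sinh((j+1)\beta)/\sinh\beta$.

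A run of blocks of ranks less than $k$ has fewer than $2^k$ blocks, hence at most $w_k$ sites. Crossing it changes norms by a factor $e^{O(w_k)}=r_k^{o(1)}$. Moving away from the origin in a fixed direction, call a block a \emph{record} if its rank exceeds those of all blocks met before it, including the one containing the origin. A record of rank $k$ is preceded by at most $w_k$ sites, and it is separated from the next record by at most $w_k$ sites.

\subsection{Proof of Theorem~\ref{t:ex}(a)}

Let $S^\pm_N$ be the Simon--Stolz sums over the two half-lines. Let $k<k'$ be the ranks of consecutive records on the left, and write $r=r_k$. Going left, we cross the free stretch of a block before its barrier. So $\|A(E,n)\|^{-2}$ equals $r^{o(1)}$ on the free stretch of the first record, and $r^{-\beta+o(1)}$ on that of the second. Up to the end of the latter, there are only $r^{o(1)}$ other sites. Therefore
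\[
S^-_N=r^{o(1)}\big(r+Nr^{-\beta}\big),\qquad r_k\le N\le r_{k'}.
\]
With $N=r^t$, this reads
\[
\frac{\log S^-_N}{\log N}=\frac{\max(1,t-\beta)+o(1)}t.
\]
The range of $t$ starts at $1$ and contains $[1,3]$. The main term has maximum $1$ at $t=1$ and minimum $1/(1+\beta)$ at $t=1+\beta$. These are the exponents for $H^-_\omega$.

Since $S^-_N\le S_N\le2N+1$, the whole line has the same exponents once we bound $S^+_N$ at $N=\lceil r^{1+\beta}\rceil\le\ell_{k+1}$. Between two blocks of rank $k$ there is one of higher rank. So the first block of rank at least $k$ on the right has rank greater than $k$. Its barrier starts after at most $w_k$ sites and extends at least to $N$. Hence
\[
S^+_N\le w_k+1+\sum_{j\ge0}\min\big(1,e^{Cw_k-2\beta j}\big)=O(w_k)=r^{o(1)}.
\]

Theorem~\ref{t:inf} and its reflection now give the local dimensions. The inequality $\ul D<1$ excludes an absolutely continuous part, and $\ol D>0$ excludes atoms. The vector $\delta_0$ is cyclic for $H^-_\omega$. For $H_\omega$, covariance extends the conclusion to every $\delta_n$. \qed

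\subsection{Proof of Theorem~\ref{t:ex}(b)}

By (a) and stability under finite rank perturbations, $H^+_\omega$ has no absolutely continuous spectrum in $(-2,2)$. Going right, we meet each barrier first. So $\|A(E,n)\|^{-2}=r_k^{-\beta+o(1)}$ on the free stretch of a record of rank $k$. If $E>E_c$, then $\beta<1$ and $S^+_\infty=\infty$, so $E$ is not an eigenvalue.

Let $E<E_c$, so that $\beta>1$. Let $b$ be the first site after the barrier of a record of rank $k$. By Lemma~\ref{l:blocks}(a), for almost every $E$ we have $\|\vec\psi^+_b\|^2\le r_k^{-\beta+o(1)}$. This bound persists up to the beginning of the next record. On a barrier $H_\omega-E\ge2-E$, so the sum of $|\psi^+_n|^2$ over the barrier is at most a constant times its sum over the two adjacent sites. Altogether,
\[
\sum_{n\ge0}|\psi^+_n(E)|^2\le C+\sum_kr_k^{1-\beta+o(1)}<\infty.
\]
By (R2), (R3) and Step 2 in the proof of Theorem~\ref{t:measure}, the measure $\nu_{\omega,\lambda}$ is pure point on $(-2,E_c)$ for almost every $\lambda$. Diffuseness lets us take $\lambda=0$, as in the proof of Theorem~\ref{t:inf}. \qed

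\medskip

We have not tried to optimize the powers of the logarithm in Theorem~\ref{t:measure}. We do not know the smallest weight that can be used in part (b) of that theorem, or how far \eqref{eq:loglog} can be relaxed. It would also be interesting to extend Theorems~\ref{t:ruelle} and~\ref{t:measure} to operators on a strip.

\begin{thebibliography}{BDFL}

\bibitem[A]{A} J.~Aaronson, \emph{An Introduction to Infinite Ergodic Theory}, Amer. Math. Soc., Providence, 1997.

\bibitem[BD]{BD} R.~Bessonov, S.~Denisov, A spectral Szeg\H{o} theorem on the real line, \emph{Adv. Math.} \textbf{359} (2020), 106851.

\bibitem[BDFL]{BDFL} M.~Boshernitzan, D.~Damanik, J.~Fillman, M.~Luki\'c, Ergodic Schr\"odinger operators in the infinite measure setting, arXiv:1907.12471.

\bibitem[BP]{BP} S.~Breimesser, D.~Pearson, Asymptotic value distribution for solutions of the Schr\"odinger equation, \emph{Math. Phys. Anal. Geom.} \textbf{3} (2000), 385--403.

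\bibitem[C]{C} L.~Carleson, On convergence and growth of partial sums of Fourier series, \emph{Acta Math.} \textbf{116} (1966), 135--157.

\bibitem[GK]{GK} F.~Germinet, A.~Klein, A characterization of the Anderson metal-insulator transport transition, \emph{Duke Math. J.} \textbf{124} (2004), 309--350.

\bibitem[G]{G} I.~Guarneri, Spectral properties of quantum diffusion on discrete lattices, \emph{Europhys. Lett.} \textbf{10} (1989), 95--100.

\bibitem[JL]{JL} S.~Jitomirskaya, Y.~Last, Power-law subordinacy and singular spectra. I. Half-line operators, \emph{Acta Math.} \textbf{183} (1999), 171--189.

\bibitem[KMP]{KMP} W.~Kirsch, S.~Molchanov, L.~Pastur, One-dimensional Schr\"odinger operator with unbounded potential: the pure point spectrum, \emph{Funct. Anal. Appl.} \textbf{24} (1990), 176--186.

\bibitem[KLS]{KLS} A.~Kiselev, Y.~Last, B.~Simon, Modified Pr\"ufer and EFGP transforms and the spectral analysis of one-dimensional Schr\"odinger operators, \emph{Comm. Math. Phys.} \textbf{194} (1998), 1--45.

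\bibitem[K84]{K84} S.~Kotani, Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators, in \emph{Stochastic Analysis (Katata/Kyoto, 1982)}, North-Holland, 1984, 225--247.

\bibitem[K86]{K86} S.~Kotani, Lyapunov exponents and spectra for one-dimensional random Schr\"odinger operators, \emph{Contemp. Math.} \textbf{50} (1986), 277--286.

\bibitem[La]{La} Y.~Last, Quantum dynamics and decompositions of singular continuous spectra, \emph{J. Funct. Anal.} \textbf{142} (1996), 406--445.

\bibitem[LS]{LS} Y.~Last, B.~Simon, Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schr\"odinger operators, \emph{Invent. Math.} \textbf{135} (1999), 329--367.

\bibitem[Re]{Re} C.~Remling, The absolutely continuous spectrum of Jacobi matrices, \emph{Ann. of Math.} \textbf{174} (2011), 125--171.

\bibitem[Ru]{Ru} D.~Ruelle, Ergodic theory of differentiable dynamical systems, \emph{Publ. Math. IH\'ES} \textbf{50} (1979), 27--58.

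\bibitem[S]{S} B.~Simon, Spectral analysis of rank one perturbations and applications, \emph{CRM Proc. Lecture Notes} \textbf{8} (1995), 109--149.

\bibitem[SS]{SS} B.~Simon, G.~Stolz, Operators with singular continuous spectrum. V. Sparse potentials, \emph{Proc. Amer. Math. Soc.} \textbf{124} (1996), 2073--2080.

\bibitem[SW]{SW} B.~Simon, T.~Wolff, Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians, \emph{Comm. Pure Appl. Math.} \textbf{39} (1986), 75--90.

\bibitem[Z]{Z} A.~Zlato\v s, Sparse potentials with fractional Hausdorff dimension, \emph{J. Funct. Anal.} \textbf{207} (2004), 216--252.

\end{thebibliography}

\end{document}
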